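\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathscr L}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ASL}{ASL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\flag}{flag}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Fluctuations of the randomised integer hull]{Gaussian fluctuations of the randomised integer hull of a large polytope}
\author{Claude}
\date{Autonomous unpublished manuscript}

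\begin{abstract}
We prove a central limit theorem for the number of vertices of the convex hull of the points of a randomly rotated and translated lattice inside a large convex polytope. The result holds for every polytope in every dimension $d\geq2$, and the variance is asymptotic to a positive multiple of the $(d-1)$st power of the logarithm of the diameter. For a generic polytope this multiple depends only on the number of flags, because the lattices seen from different edges become independent.
\end{abstract}

\maketitle

\section{Introduction}

The integer hull of a polytope, that is, the convex hull of the lattice points it contains, is a basic object of integer programming. Hayes and Larman \cite{HL83} and Cook, Hartmann, Kannan and McDiarmid \cite{CHKM92} bounded its number of vertices by a power of the logarithm of the size of the data. Logarithmic growth also occurs for the convex hull of independent random points in a polytope, as shown by R\'enyi and Sulanke \cite{RS63} and B\'ar\'any and Buchta \cite{BB93}. In order to compare the two situations, B\'ar\'any and Matou\v sek \cite{BM05} introduced the \emph{randomised integer hull}, in which the lattice is
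\[
 \LL=(\Z^d+x)K
\]
with $x\in[0,1]^d$ and $K\in\SO(d)$ independent and uniformly distributed. Let $P\subset\R^d$ be a convex polytope with nonempty interior, and let $V_t$ be the number of vertices of $\conv(tP\cap\LL)$. Their estimates give $\E V_t\asymp(\log t)^{d-1}$, as for independent points. See \cite{Bar08,NR21,BB26} for more on this analogy.

For independent points the fluctuations are also understood. The central limit theorem is due to Groeneboom \cite{Gro88} for polygons and to B\'ar\'any and Reitzner \cite{BR10} for polytopes, and Calka and Yukich \cite{CY17} found the asymptotic variance for simple polytopes. These proofs use the independence of disjoint regions, which a lattice does not have. To our knowledge, neither the order of the variance of $V_t$ nor a limit law has been available, even for a triangle.

The purpose of this paper is to determine both. A \emph{flag} of $P$ is a chain of faces $F_0\subset\dots\subset F_d=P$ with $\dim F_j=j$, and $\flag(P)$ is the number of flags. The condition of \emph{nonresonance} is defined in Section~\ref{sec:res}; it holds for the convex hull of almost every finite set of points. Our main theorem reads as follows.

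\begin{theorem}\label{thm:main}
Let $d\geq2$ and let $P\subset\R^d$ be any convex polytope with nonempty interior. There is $\sigma_P>0$ such that, as $t\to\infty$,
\[
 \Var V_t\sim\sigma_P^2(\log t)^{d-1}
 \qquad\text{and}\qquad
 \frac{V_t-\E V_t}{\sqrt{\Var V_t}}\ \Rightarrow\ \mathcal N(0,1).
\]
If $P$ is nonresonant, then $\sigma_P^2=\sigma_d^2\flag(P)$, where $\sigma_d$ depends only on $d$ and is given by \eqref{eq:sigma}.
\end{theorem}

The guiding idea comes from the work of Lutsko and Marklof \cite{LM26} on the periodic Ehrenfest model. There a single lattice is viewed in the many frames determined by the faces of a polyhedron. If the faces are nonresonant, then the product equidistribution theorem of Marklof and Str\"ombergsson \cite{MS14} makes the rescaled lattices independent, and the dynamics loses its memory. We attach rescaled lattices to the flags of $P$ and prove a loss of memory of the same kind. In the plane it follows from the same product theorem. In dimension $d\geq3$ we show that there are only two resonances, parallelism and lattice duality.

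We borrow several other ideas. The description of lattice hulls by the diagonal group goes back to Kontsevich and Suhov \cite{KS99}. Averaging along a direction which moves one lattice and fixes another, combined with the Cauchy--Schwarz inequality, is taken from Bj\"orklund, Einsiedler and Gorodnik \cite{BEG20}. Martingale arguments for the diagonal group were used by Dolgopyat and Fayad \cite{DF20}. The central limit theorem of \cite{BG20} for group actions concerns an invariant measure, and does not apply to the singular law of $\LL$.

The sections are arranged as follows. Section~\ref{sec:geom} divides $tP$ into cells and writes $V_t$ as a sum of bounded functions of affine lattices. Section~\ref{sec:cell} finds the limit law of one summand and bounds the moments of sums over one flag. Section~\ref{sec:res} defines resonance and identifies the pairs of cells which can be correlated, and Section~\ref{sec:prod} determines the joint law of such pairs. Section~\ref{sec:clt} proves the convergence of the variance and the central limit theorem. Section~\ref{sec:pos} shows that $\sigma_P>0$, which completes the proof of Theorem~\ref{thm:main}.

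\section{The geometric setting}\label{sec:geom}

Vectors are rows. We assume that $t$ is large and put
\[
 L=\log t,\qquad N=L^{d-1},\qquad H=(\log L)^2 .
\]
Implied constants and the constants $C,\kappa>0$ depend only on $P$ unless indicated otherwise, and may change from line to line. A quantity is \emph{negligible} if it is $O(e^{-\kappa H})$. It remains negligible when multiplied by any fixed power of $L$. A vertex of the convex hull of a discrete set is a point of the set which is not a convex combination of the others. Note that the law of $\LL$ is invariant under all translations and rotations of $\R^d$.

Let $F$ be a flag with vertex $F_0=\{v_F\}$. Its \emph{frame} is the orthonormal basis $u_1,\dots,u_d$ in which $u_j$ is parallel to $F_j$, orthogonal to $F_{j-1}$, and points into $F_j$. Let $U_F$ be the matrix with columns ${}^tu_j$. Let $p_j$ be the centroid of $F_j$, and put $c_j=(p_j-p_{j-1})\cdot u_j>0$. As $F$ varies, the simplices
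\[
 \Bigl\{z=tv_F+\sum_{j=1}^d\zeta_j(p_j-p_{j-1}):\ t=\zeta_0\geq\zeta_1\geq\dots\geq\zeta_d\geq0\Bigr\}
\]
tile $tP$. An \emph{index} is a pair $i=(F,n)$ with $n\in\Z_{\geq0}^{d-1}$. Its \emph{cell} is the part of this simplex where
\[
 e^{n_j}\leq\zeta_j/\zeta_{j+1}<e^{n_j+1}\qquad(1\leq j<d).
\]
Define $s=s(i)\in\R^d$ by $\sum_js_j=0$ and $s_j-s_{j+1}=n_j+\log(c_j/c_{j+1})$, and put
\[
 g_i=U_F\diag(e^{-s_1},\dots,e^{-s_d}),\qquad A_i=s_1-s_d .
\]
For $r\in\Z^{d-1}$ let $a_r$ be the diagonal matrix with $g_{(F,n+r)}=g_{(F,n)}a_r$. The number of $n$ with $s_1\leq L$ is $\omega_dN+O(L^{d-2})$, where $\omega_d=d^{d-1}/((d-1)!)^2$.

The next lemma is a form of the reflection argument of \cite{HL83}.

\begin{lemma}\label{lem:bounded}
For every affine lattice $\Lambda$ of covolume one, each cell contains $O(1)$ vertices of $\conv(tP\cap\Lambda)$, and these satisfy $\zeta_1\cdots\zeta_d\ll1$.
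\end{lemma}

\begin{proof}
Let $h$ be the affine function giving the distance to the hyperplane of a facet of $tP$, and let $m$ be the least index such that $tF_m$ is not contained in this facet. Then $h(tp_j)=0$ for $j<m$ and $h(tp_j)\asymp t$ for $j\geq m$. Hence $h(z)\asymp\zeta_m$ on the simplex, and $h$ does not depend on the coordinates $\zeta_j$ with $1\leq j<m$. It follows that $tP$ contains a parallelepiped centred at $z$ of volume $\gg\zeta_1\cdots\zeta_d$. If this product is large, then by Minkowski's theorem $z$ is not a vertex.

On the cell, the ratios $h(z)/t$ (for $m=0$) and $h(z)/(\zeta_1e^{s_m-s_1})$ (for $m\geq1$) are $\asymp1$. Divide the cell into $O(1)$ parts on which each ratio varies by a factor of at most $2$. If $z\neq z'$ are lattice points in one part and $\zeta_1'\leq\zeta_1$, then $h(z')\leq2h(z)$ for every facet. So $2z-z'\in tP\cap\Lambda$, and $z$ is not a vertex.
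\end{proof}

The \emph{chart} of $i$ is the volume-preserving map $z\mapsto(z-tv_F)g_i$. Put
\[
 \Lambda_i=(\LL-tv_F)g_i,\qquad \Lambda_i^0=\Z^dKg_i,\qquad Q_i=(tP-tv_F)g_i .
\]
By Lemma~\ref{lem:bounded}, the chart maps all vertices in the cell into a fixed cube $[-C_0,C_0]^d$. Let $R_i$ be the intersection of this cube with the image of the cell. For sets $R\subset Q$, let $\varphi_{Q,R}(\Lambda)$ be the number of vertices of $\conv(\Lambda\cap Q)$ in $R$, and put $\varphi_i=\varphi_{Q_i,R_i}$. Almost surely,
\begin{equation}\label{eq:sum}
 V_t=\sum_i\varphi_i(\Lambda_i).
\end{equation}
The limiting model of $\varphi_i$ is $\varphi=\varphi_{Q_\infty,R_\infty}$, where
\[
 Q_\infty=\R_{\geq0}^d,\qquad R_\infty=\{w\in(0,C_0]^d:1\leq w_j/w_{j+1}<e\ \ (1\leq j<d)\}.
\]
The proof of Lemma~\ref{lem:bounded} shows that $\varphi$ is bounded and does not depend on the large constant $C_0$.

\section{Limit law for a single cell}\label{sec:cell}

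Let $X$ and $X_0$ be the spaces of affine lattices and of lattices of covolume one, with invariant probability measures $\mu$ and $\mu_0$. For a function $\psi$ on $X$, let $\bar\psi$ be its average over all translates of the argument, and put $\psi^\perp=\psi-\bar\psi$. We also regard $\bar\psi$ as a function on $X_0$. For an affine map $g$ we write $(\psi\circ g)(\Lambda)=\psi(\Lambda g)$.

Siegel's formula \cite{Sie45} states that $\sum_{\xi\in\Lambda\setminus\{0\}}f(\xi)$ has $\mu_0$-mean $\int f$. For the counting function $\mathcal N_B(\Lambda)=\#(\Lambda\cap B)$ on $X$, unfolding and Siegel's formula give
\begin{equation}\label{eq:palm}
\begin{gathered}
 \mu(\psi\,\mathcal N_B)=\int_B\int_{X_0}\psi(\Lambda+z)\,d\mu_0(\Lambda)\,dz,\\
 \mu(\mathcal N_B)=\vol B,\qquad \Cov(\mathcal N_B,\mathcal N_{B'})=\vol(B\cap B').
\end{gathered}
\end{equation}
Thus $\Lambda$ meets $B$ with probability at most $\vol B$, and misses $B$ with probability at most $1/\vol B$.

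Let $\mathcal O_\eta$ be the open $\eta$-ball about the identity for a left-invariant metric on $\ASL(d,\R)$. Let $\osc_\eta\psi(\Lambda)$ be the oscillation of $\psi$ on $\Lambda\mathcal O_\eta$, and put
\[
 \|\psi\|=\sup|\psi|+\sup_{0<\eta<1}\eta^{-\alpha}\mu(\osc_\eta\psi),\qquad\alpha=\frac1{4d^2}.
\]
Functions of finite norm are continuous almost everywhere. We have $\|\psi\psi'\|\ll\|\psi\|\|\psi'\|$ and $\|\bar\psi\|\ll\|\psi\|$. Composition with $w\mapsto wM+b$ increases the norm by a factor $O((\|M\|+|b|)^C)$.

The following lemma uses Macbeath regions in the manner of \cite{BL88}.

\begin{lemma}\label{lem:local}
Let $Q$ be an intersection of $O(1)$ closed half-spaces and let $R\subset Q\cap[-C_0,C_0]^d$ be convex. For large $\rho$ put $Q^\rho=Q\cap[-\rho,\rho]^d$ and $\eta=\rho^{-2d}$. For all $\Lambda$ outside a set of measure $O(\rho^{-1/2d})$,
\[
 \varphi_{Q,R}(\Lambda g)=\varphi_{Q^\rho,R}(\Lambda)\qquad(g\in\mathcal O_\eta).
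\]
\end{lemma}

\begin{proof}
Put $\delta=\rho^{-1/2d}$. Discard those $\Lambda$ which have a point within $C\eta\rho$ of $\partial Q^\rho\cup\partial R$, or a point of $R$ within $2\delta$ of $\partial Q$. They have measure $O(\delta)$. For the others, $g$ maps $\Lambda\cap Q^\rho$ onto $\Lambda g\cap Q^\rho$ and preserves membership of $R$. Since $g$ is affine, $\varphi_{Q^\rho,R}(\Lambda g)=\varphi_{Q^\rho,R}(\Lambda)$.

Suppose that $p\in R$ is a vertex of $\conv(\Lambda g\cap Q^\rho)$ but not of $\conv(\Lambda g\cap Q)$. Choose a closed half-space with $p$ on its boundary which contains no other point of $\Lambda g\cap Q^\rho$. It contains a point of $Q$ outside the cube $[-\rho,\rho]^d$. Its intersection $\mathcal C$ with $Q^\rho$ therefore has diameter $\gg\rho$ and contains a half-ball of radius $\delta$. So $\mathcal C$ is a cap of volume $\gg\rho^{1/2}$ with no point of $\Lambda g$ in its interior. We show that such caps are unlikely to exist.

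Let $z$ be the centroid of a cap $\mathcal C$ of volume $\gg\rho^{1/2}$. Let $h_1,h_2,\dots$ be the affine distance functions of the $O(1)$ facets of $Q^\rho$, and put
\[
 \mathcal M(z,\lambda)=\{z':|h_a(z')-h_a(z)|\leq\lambda h_a(z)\text{ for all }a\}.
\]
An affine function which is nonnegative on $\mathcal C$ is at most $d+1$ times its value at $z$ there. Applied to the $h_a$, this gives $\mathcal C\subset\mathcal M(z,d)$ and $\rho^{1-d}\ll h_a(z)\ll\rho$. Applied to the function defining the half-space, it gives $\mathcal M(z,1/d)\subset\mathcal C$, because $\mathcal M(z,1)$ is a subset of $Q^\rho$ symmetric about $z$.

Divide these centroids into $O((\log\rho)^C)$ classes on which each $h_a$ varies by a factor of at most $1+1/10d$, and choose a centroid $z_0$ in each class. The set $\mathcal M(z_0,1/10d)$ has volume $\gg\rho^{1/2}$ and lies in $\mathcal M(z,1/2d)$ for every $z$ in the class. Outside a set of measure $O(\rho^{-1/2}(\log\rho)^C)$, the lattice $\Lambda$ meets all these sets. As $g$ moves points of $Q^\rho$ by $O(\rho^{1-2d})$, the lattice $\Lambda g$ then meets the interior of every such cap.
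\end{proof}

\begin{corollary}\label{cor:regular}
We have $\|\varphi_i\|\ll1$ and $\|\varphi\|\ll1$. Moreover $\mu(|\varphi_i-\varphi|)\ll e^{-\kappa\Delta_i}$, where $\Delta_i=\min(n_1,\dots,n_{d-1},L-s_1)$.
\end{corollary}

\begin{proof}
The first claim follows from Lemmas~\ref{lem:bounded} and~\ref{lem:local}. For the second we may assume that $\Delta_i$ is large. Let $m$ be as in the proof of Lemma~\ref{lem:bounded}. In the chart, a facet with $m=0$ is at distance $\gg e^{L-s_1}$ from the origin. A facet with $m\geq1$ passes through the origin and has inward normal $e_m+O(e^{-\Delta_i})$, and every such $m$ occurs. For $\rho=e^{\kappa\Delta_i}$ with $\kappa$ small, the symmetric differences of $Q_i^\rho$ and $Q_\infty^\rho$, and of $R_i$ and $R_\infty$, thus have volume $O(\rho^de^{-\Delta_i})$. Now apply Lemma~\ref{lem:local} to both functions.
\end{proof}

We use the standard decay of matrix coefficients on $X_0$; see \cite[Section~3]{KM99}. It states that, for some $\ell$ and all $M\in\SL(d,\R)$,
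\begin{equation}\label{eq:decay}
 |\Cov(\psi,\psi'\circ M)|\ll\|M\|^{-\kappa}\|\psi\|_{C^\ell}\|\psi'\|_{C^\ell}
\end{equation}
for smooth functions on $X_0$, where $\|\cdot\|_{C^\ell}$ bounds the invariant derivatives of order at most $\ell$.

\begin{lemma}\label{lem:mixing}
Let $\|\psi\|,\|\psi'\|\leq1$, $M\in\SL(d,\R)$ and $b\in\R^d\setminus\{0\}$.

{\rm (i)} $\mu_0\bigl(\bigl|\overline{\psi^\perp\cdot(\psi'\circ M)}\bigr|\bigr)\ll\|M\|^{-\kappa}$ and $|\Cov(\psi,\psi'\circ M)|\ll\|M\|^{-\kappa}$.

{\rm (ii)} $\bigl|\int\psi^\perp(\Lambda)\,\psi'(\Lambda+b)\,d\mu\bigr|\ll|b|^{-\kappa}$.

{\rm (iii)} $|\E\psi(\Lambda_i)-\mu(\psi)|\ll e^{-\kappa A_i}$ and $\E\osc_\eta\psi(\Lambda_i)\ll(\eta+e^{-A_i})^\kappa$.
\end{lemma}

\begin{proof}
Convolution at scale $\eta$ produces a function with $C^\ell$ norm $O(\eta^{-\ell})$. It differs from $\psi$ by at most $\osc_\eta\psi$, which is in turn dominated by a convolution of $\osc_{C\eta}\psi$. After optimising $\eta$, it is therefore enough to prove (i), (ii) and the first bound in (iii) for functions of $C^\ell$ norm at most one, with $\ell\geq2d$. The second bound in (iii) follows from the first by this domination.

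For $\Lambda\in X_0$, the Fourier coefficient of $z\mapsto\psi(\Lambda+z)$ at a point $\xi$ of the dual lattice is $O((1+|\xi|)^{-2d})$. By Siegel's formula, the first quantity in (i) is
\[
 \ll\int_{\R^d}(1+|\xi|)^{-2d}(1+|\xi\,{}^tM^{-1}|)^{-2d}\,d\xi\ll\|M^{-1}\|^{-1}\leq\|M\|^{-1/(d-1)}.
\]
Together with \eqref{eq:decay} this proves (i).

For $1\leq\lambda\leq1+\eta$ there is a matrix $I+O(\eta)$ in $\SL(d,\R)$ taking $b$ to $\lambda b$. So the integral in (ii) changes by $O(\eta)$ if $b$ is replaced by $\lambda b$. Averaging over $\lambda$ multiplies the Fourier mode $\xi$ by $O((\eta|\xi\cdot b|)^{-1/2})$. Siegel's formula now gives the bound $O(\eta+(\eta|b|)^{-1/2})$, and (ii) follows.

Finally, $\E\psi(\Lambda_i)=\E\bar\psi(\Z^dKa)$ with $a=\diag(e^{-s_j})$. We use the thickening argument of \cite{EM93}. Multiply $K$ on the right by a smoothly distributed element of an $\eta$-ball in the triangular subgroup which is not expanded by $a$. This changes the expectation by $O(\eta)$ and turns it into a matrix coefficient with a density of $C^\ell$ norm $O(\eta^{-C})$. Apply \eqref{eq:decay}.
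\end{proof}

The cell of $i$ has volume $O(e^{d(L-s_1)})$, so
\begin{equation}\label{eq:tail}
 \E\varphi_i(\Lambda_i)^2\ll\E\varphi_i(\Lambda_i)\ll e^{d(L-s_1)}.
\end{equation}

\begin{remark}
Summing Corollary~\ref{cor:regular}, Lemma~\ref{lem:mixing}(iii) and \eqref{eq:tail} over $i$ gives $\E V_t=\omega_d\,\mu(\varphi)\flag(P)N+O(L^{d-2})$. Here $\mu(\varphi)>0$, since $\varphi\geq1$ near $\Z^d+w$ when $w$ is a small interior point of $R_\infty$.
\end{remark}

We next average over small motions of $\LL$. For a skew-symmetric matrix $Z$ put $\|Z\|_i=\|g_i^{-1}Zg_i\|$. For $a<b$ let $Z_{ab}$ be the generator of the rotations of the plane spanned by $u_a,u_b$, with $u_aZ_{ab}=u_b$. Then
\begin{equation}\label{eq:norm}
 \Bigl\|\sum_{a<b}x_{ab}Z_{ab}\Bigr\|_i\asymp\max_{a<b}|x_{ab}|e^{s_a-s_b}.
\end{equation}
A \emph{sweep of length $T$} for $i$ is a family $(\sigma_\theta)_{0\leq\theta\leq1}$ of one of two kinds:
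\begin{itemize}
\item the rotations $e^{\theta Z}$ about $tv_F$, where $e^Z$ is a plane rotation by an angle at most $1$ and $\|Z\|_i=T$;
\item the translations by $\theta b$, where $|bg_i|=T$.
\end{itemize}
For a function $Y$ of $\LL$ put $\langle Y\rangle=\int_0^1Y(\LL\sigma_\theta)\,d\theta$. By invariance of the law of $\LL$,
\begin{equation}\label{eq:sweep}
 \bigl|\E[YG]-\E[\langle Y\rangle G]\bigr|\leq\sup|Y|\cdot\sup_\theta\E|G(\LL\sigma_\theta)-G(\LL)|.
\end{equation}
Let $\psi_\theta$ be the composition of $\psi$ with the map induced by $\sigma_\theta$ in the chart.

\begin{lemma}\label{lem:sweep}
Let $A_i\geq H^2/2$, $1\leq T\leq e^H$ and $\|\psi\|\leq1$. Assume that $\mu(\psi)=0$ for a rotation sweep, and that $\bar\psi=0$ for a translation sweep. Then
\[
 \|\psi_\theta\|\ll T^C,\qquad|\mu(\psi_\theta\psi_{\theta'})|\ll(T|\theta-\theta'|)^{-\kappa},\qquad\E\langle\psi(\Lambda_i)\rangle^2\ll T^{-\kappa}.
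\]
\end{lemma}

\begin{proof}
For translations the first two bounds are immediate from Lemma~\ref{lem:mixing}(ii). For rotations let $M_\theta=g_i^{-1}e^{\theta Z}g_i$. The formula for a plane rotation gives $\|M_\theta\|\ll T^2$ and $\|M_\theta-M_\theta^{-1}\|\asymp|\theta|T$. Hence $\|M_\theta\|^{d-1}\gg|\theta|T$, and Lemma~\ref{lem:mixing}(i) applies. For the last bound, apply Lemma~\ref{lem:mixing}(iii) to $(\int\psi_\theta\,d\theta)^2$. The error $O(T^Ce^{-\kappa H^2})$ is smaller than the stated bound.
\end{proof}

\begin{proposition}\label{prop:moment}
Let $S$ be a set of at most $L^d$ indices with the same flag. If $\|\psi_i\|\ll1$ and $\mu(\psi_i)=0$ for $i\in S$, then
\[
 \Bigl\|\sum_{i\in S}\psi_i(\Lambda_i)\Bigr\|_{L^4}\ll H^C|S|^{1/2}.
\]
\end{proposition}

\begin{proof}
Divide $S$ into $H^{O(1)}$ classes such that, on each class, every coordinate $n_j$ is either constant, or is at least $H^2$ and constant modulo $\lceil3H\rceil$. It suffices to treat one class.

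Let $n_j$ be a coordinate of the second kind. Let $Y_m$ be the sum of the terms with $n_j=m$, and $\Sigma_m$ the sum of those with $n_j<m$. Consider the sweep in the direction $Z_{j,j+1}$ which has length $e^H$ when $n_j=m$. By \eqref{eq:norm} it moves the lattices occurring in $\Sigma_m$ by $O(e^{-2H})$. Lemmas~\ref{lem:mixing}(iii) and~\ref{lem:sweep} and \eqref{eq:sweep} show that $\E[Y_m\Sigma_m^3]$ is negligible. Up to a negligible error, therefore,
\[
 \E(\Sigma_m+Y_m)^4\leq\E\Sigma_m^4+8\E[\Sigma_m^2Y_m^2]+3\E Y_m^4\leq\bigl(\|\Sigma_m\|_{L^4}^2+4\|Y_m\|_{L^4}^2\bigr)^2 .
\]
By induction, $\|\sum_mY_m\|_{L^4}^2\leq4\sum_m\|Y_m\|_{L^4}^2$ up to a negligible error. Repeat the argument for each $Y_m$ with the remaining coordinates.
\end{proof}

\section{Resonance of the flags}\label{sec:res}

The frames of two flags $F,F'$ are \emph{parallel} if $u_j'=\pm u_j$ for all $j$, and \emph{reversed} if $u_j'=\pm u_{d+1-j}$ for all $j$. For $d\geq3$, two flags are \emph{resonant} if their frames are parallel or reversed. For $d=2$, they are resonant if the tangent of the angle between their edges is rational or infinite. The polytope $P$ is \emph{nonresonant} if any two resonant flags have the same edge.

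Two parallel faces of the same dimension with a common point coincide. So distinct flags with parallel frames have distinct vertices, and in a nonresonant polytope $F$ is resonant only with itself and with the flag $\widetilde F$ obtained by changing its vertex.

\begin{remark}
If $d\geq3$, no two edges are parallel, and no edge is orthogonal to a facet, then $P$ is nonresonant. In every dimension, resonance of the convex hull of finitely many points implies one of countably many nontrivial algebraic relations among them. It therefore occurs only on a null set of configurations.
\end{remark}

Call an index \emph{good} if
\begin{itemize}
\item $s_1\leq L-H^2$ and $|2s_1-s_d-L|\geq H^2$;
\item the numbers $s_a-s_b$ with $a<b$ are at least $H^2$, and any two of them differ by at least $H^2$.
\end{itemize}
All but $O(H^2L^{d-2})$ of the indices with $s_1\leq L+H^2$ are good. For good indices $i=(F,n)$ and $i'=(F',n')$ put
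\[
 D(i,i')=\sup_{Z\neq0}\bigl|\log(\|Z\|_i/\|Z\|_{i'})\bigr|,\qquad D_H=\min(D(i,i'),H).
\]

\begin{lemma}\label{lem:pair}
If $i,i'$ are good and $\|\psi\|,\|\psi'\|\leq1$, then
\[
 \E[\psi(\Lambda_i)\psi'(\Lambda_{i'})]=\mu(\psi)\mu(\psi')+O(e^{-\kappa D_H}).
\]
\end{lemma}

\begin{proof}
Split both functions as $\bar\psi+\psi^\perp$. The mixed terms vanish on averaging over $x$.

By \eqref{eq:norm}, the supremum defining $D$ is attained, up to $O(1)$, at a generator $Z_{ab}$ of one of the two frames. After exchanging $i$ and $i'$ if necessary, we obtain a rotation sweep of length $e^{D_H/2}$ for $i$ which moves $\Lambda^0_{i'}$ by $O(e^{-D_H/2})$. Lemmas~\ref{lem:mixing}(iii) and~\ref{lem:sweep} and \eqref{eq:sweep} give the claim for $\bar\psi\bar\psi'$.

The matrix $M=g_{i'}^{-1}g_i$ satisfies $e^D\leq\|M\|\|M^{-1}\|\leq\|M\|^d$. So there is a translation sweep of length $e^{D_H/2d}$ for $i$ which moves $\Lambda_{i'}$ by at most $e^{-D_H/2d}$. The same lemmas bound the term $\psi^\perp\psi'^\perp$.
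\end{proof}

We say that the pair $(i,i')$ has \emph{type} $(F,F',r)$ in the following cases:
\begin{itemize}
\item $d=2$ or the frames are parallel, and $r=n'-n$;
\item $d\geq3$, the frames are reversed, and $r_j=n_j'-n_{d-j}$.
\end{itemize}
Other pairs have no type.

\begin{lemma}\label{lem:types}
If $i,i'$ are good and $D=D(i,i')\leq H$, then $(i,i')$ has a type, and $|r|\ll1+D$.
\end{lemma}

\begin{proof}
For $d=2$ this follows from \eqref{eq:norm}. Let $d\geq3$. The $Z_{ab}$ and the $Z'_{ab}$ are two orthogonal bases of the skew-symmetric matrices. There are finitely many flags, so the nonzero inner products between these bases are bounded away from zero. If $Z_{ab}$ is not orthogonal to $Z'_{a'b'}$, then \eqref{eq:norm}, applied in both directions, gives
\[
 |(s_a-s_b)-(s'_{a'}-s'_{b'})|\leq D+O(1).
\]
As $i'$ is good, this holds for at most one pair $(a',b')$, and so $Z_{ab}=\pm Z'_{a'b'}$. The two frames thus have the same coordinate planes. Since $d\geq3$, each axis is an intersection of two such planes. Hence $u'_{\pi(a)}=\pm u_a$ for a permutation $\pi$, and
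\[
 |s'_{\pi(a)}-s'_{\pi(b)}|=|s_a-s_b|+O(1+D).
\]
The gaps are at least $H^2$, so $\pi$ preserves betweenness. It is therefore the identity or the reversal, and the bound on $r$ follows.
\end{proof}

\section{Product equidistribution and pair correlations}\label{sec:prod}

All limits in this section are taken as $t\to\infty$ and are uniform over good indices. Flags with parallel frames see the same linear lattice from two distant points. The next proposition shows that the two translations become independent. Its last case adapts an argument of Elkies and McMullen \cite{EM04}.

\begin{proposition}\label{prop:shift}
For fixed $y\neq0$, the law of $(\Z^dK+ty)g_i$ converges to $\mu$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:mixing}(iii) the laws are tight, and every limit $\nu$ along a sequence projects to $\mu_0$. We may assume that the flag is fixed along the sequence. Put $y_j=y\cdot u_j$. Replacing $K$ by $Ke^{\theta Z}$ shows that the law is invariant under the affine map
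\begin{equation}\label{eq:inv}
 w\mapsto wg_i^{-1}e^{\theta Z}g_i+ty(I-e^{\theta Z})g_i .
\end{equation}
Below, $\tau\in\R$ is arbitrary and fixed.

Suppose that $y_a\neq0$ for some $a<d$. Take $Z=Z_{ad}$ and $\theta=\tau e^{s_d-L}$. Then \eqref{eq:inv} converges to the translation by $-\tau y_ae_d$. For $\mu_0$-almost every $\Lambda$, the flow along a coordinate axis is uniquely ergodic on $\R^d/\Lambda$. Hence $\nu=\mu$.

Now let $y=y_du_d$ and $Z=Z_{1d}$, and put $\lambda=e^{2s_1-s_d-L}$. As the indices are good, we may assume that $\lambda\to0$ or $\lambda\to\infty$. In the first case take $\theta=\tau e^{s_1-L}$. Then \eqref{eq:inv} converges to the translation by $\tau y_de_1$, and again $\nu=\mu$.

In the second case take $\theta=\tau e^{s_d-s_1}$. Then \eqref{eq:inv} converges to the unipotent flow $w\mapsto w+\tau w_1e_d$. This flow is ergodic on $X_0$, so almost every ergodic component of $\nu$ projects to $\mu_0$. By Ratner's theorem \cite{Rat91}, each component is the invariant probability measure on a closed orbit of a connected subgroup containing the flow. The subgroup maps onto $\SL(d,\R)$. It is therefore either $\ASL(d,\R)$ or the stabiliser of a point $c$, and in the latter case $c_1=0$. If the orbit of $\Lambda+b$, with $\Lambda\in X_0$, under this stabiliser has finite volume, then $q(b-c)\in\Lambda$ for some integer $q\geq1$. So $\Lambda+qb$ meets the hyperplane $w_1=0$.

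We must show that this has $\nu$-probability zero for each $q$. Passing from $b$ to $qb$ only replaces $y$ by $qy$. It thus suffices to show, for fixed $C_1$ and small $\epsilon$, that $(\Z^dK+ty)g_i$ has on average $O_{C_1,y}(\epsilon^{1/2})$ points in the box $B$ when $t$ is large, where
\begin{align*}
 B&=\{|w_1|<\epsilon,\ |w_j|<C_1\ (1<j<d),\ |w_d|<C_1\},\\
 B'&=\{|w_1|<2\epsilon,\ |w_j|<C_1\ (1<j<d),\ |w_d|<1/\epsilon\}.
\end{align*}
For the rest of the proof, constants may depend on $C_1$ and $y$.

Fix $m\in\Z^d$ and let $w=(mK+ty)g_i$. The point $mK$ is uniformly distributed on a sphere. If $w\in B$ is possible, this sphere has radius $\asymp t$. In the relevant range, $(w_1,\dots,w_{d-1})$ then has a density which is constant up to a bounded factor. For fixed $w_2,\dots,w_{d-1}$, the coordinate $w_d$ is a monotone function of $w_1^2$ with derivative of size $\asymp\lambda$. Let $u_0$ be the infimum of the values of $w_1^2$ for which $w\in B$. Then $w\in B$ implies $0\leq w_1^2-u_0\ll1/\lambda$. On the other hand, $w\in B'$ whenever $0\leq w_1^2-u_0\leq\kappa/(\epsilon\lambda)$; here we use $\lambda\to\infty$. The function $(\sqrt{u_0+u}-\sqrt{u_0})/\sqrt u$ is nondecreasing in $u$, and so
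\[
 \mathbb P(w\in B)\ll\epsilon^{1/2}\,\mathbb P(w\in B').
\]
It remains to show that the expected number of points in $B'$ is $O(1)$. Their number is at most $1+\#\{k\in\Z^d\setminus\{0\}:kKg_i\in2B'\}$. Let $l_1,\dots,l_d$ be the side lengths of $2B'g_i^{-1}$, of which $l_1$ is the largest. A vector $k$ is counted only if $|k|\ll l_1$, and then with probability $O(l_2\cdots l_d|k|^{1-d})$. The sum over $k$ is $O(\vol B')=O(1)$.
\end{proof}

We use the following planar case of \cite[Theorems~7 and~9]{MS14}, in which $a_n=\diag(e^{-n/2},e^{n/2})$ and $n\to\infty$. For any lattice $\Gamma<\SL(2,\R)$, the point $\Gamma Ka_n$ equidistributes in $\Gamma\backslash\SL(2,\R)$. If $M,M'\in\SL(2,\R)$ and $M'M^{-1}$ is not proportional to a rational matrix, then $(\Z^2MKa_n,\Z^2M'Ka_n)$ equidistributes in $X_0\times X_0$.

\begin{theorem}\label{thm:product}
Let $(i,i')$ range over good pairs of a fixed type $(F,F',r)$.

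{\rm (i)} The law of $(\Lambda_i^0,\Lambda_{i'}^0)$ converges to a measure with marginals $\mu_0$, which is mixing for the action of $\Z^{d-1}$ induced by shifts of $n$. If $F$ and $F'$ are not resonant, this measure is $\mu_0\times\mu_0$.

{\rm (ii)} If $F\neq F'$ have parallel frames, then $(\Lambda_i,\Lambda_{i'})$ converges in law to $(\Lambda+z,(\Lambda+z')M)$. Here $M=g_i^{-1}g_{i'}$ depends only on the type, $\Lambda$ has law $\mu_0$, and $z,z'$ are independent and uniform modulo $\Lambda$.
\end{theorem}

\begin{proof}
For parallel frames, $\Lambda_{i'}^0=\Lambda_i^0M$. For reversed frames in dimension $d\geq3$, the self-duality of $\Z^d$ gives $\Lambda_{i'}^0=(\Lambda_i^0)^*M'$, where ${}^*$ denotes the dual lattice and $M'$ is an antidiagonal matrix depending only on the type. In both cases (i) follows from Lemma~\ref{lem:mixing}.

Let $d=2$. Write $U_F$ as a rotation $O_F$ times a diagonal matrix. Since $\SO(2)$ is commutative, the two lattices are $\Z^2O_FKa_n$ and $\Z^2O_{F'}Ka_n$, up to fixed diagonal matrices on the right. The rotation $O_{F'}O_F^{-1}$ is proportional to a rational matrix exactly when the flags are resonant. If they are not, the limit is $\mu_0\times\mu_0$ by the result just quoted. If they are, the stabilisers of $\Z^2O_F$ and $\Z^2O_{F'}$ intersect in a lattice $\Gamma$, and the pair is a continuous function of $\Gamma Ka_n$. Both limits are mixing by the Howe--Moore theorem.

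For (ii), note that $\Lambda_{i'}=(\Lambda_i+t(v_F-v_{F'})g_i)M$, and that given $K$ the affine lattice $\Lambda_i$ is a uniform translate of $\Lambda_i^0$. Apply Proposition~\ref{prop:shift} with $y=v_F-v_{F'}\neq0$.
\end{proof}

To each good index we attach a \emph{base term} and a \emph{fibre term},
\[
 \beta_i=\bar\varphi(\Lambda_i^0)-\mu(\varphi),\qquad\gamma_i=\varphi^\perp(\Lambda_i).
\]

\begin{corollary}\label{cor:lln}
Fix a type. Let $\Pi_n=\beta_i\beta_{i'}$ or, if the frames are parallel, $\Pi_n=\gamma_i\gamma_{i'}$. There is a constant $c$ such that
\[
 \lim_{W\to\infty}\ \limsup_{t\to\infty}\ \sup_{\mathcal W}\ \E\Bigl|\frac1{|\mathcal W|}\sum_{n\in\mathcal W}(\Pi_n-c)\Bigr|=0,
\]
where $\mathcal W$ runs over the cubes of side $W$ in $\Z^{d-1}$ on which $i$ and $i'$ are good. For base terms of nonresonant flags, $c=0$. For fibre terms, $c=\mu(\varphi^\perp\cdot\varphi^\perp\circ a_r)$ if $F=F'$, and $c=0$ otherwise.
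\end{corollary}

\begin{proof}
By Theorem~\ref{thm:product}, or by Lemma~\ref{lem:mixing}(iii) for fibre terms with $F=F'$, the underlying pair of lattices has a limit law. The product $\Pi_n$ is a fixed bounded function of this pair, continuous almost everywhere for that law. So its mean tends to a constant $c$, which has the stated values. For each $r'$, the expectation of $(\Pi_n-c)(\Pi_{n+r'}-c)$ tends to a limit $c_{r'}$.

It suffices to show that $c_{r'}\to0$ as $r'\to\infty$. For base terms, and for fibre terms with $F=F'$, this is the mixing property. In the remaining case the independence of $z$ and $z'$ gives
\[
 |c_{r'}|\ll\mu_0\bigl(\bigl|\overline{\varphi^\perp\cdot\varphi^\perp\circ a_{r'}}\bigr|\bigr),
\]
which tends to zero by Lemma~\ref{lem:mixing}(i).
\end{proof}

\section{The central limit theorem}\label{sec:clt}

The \emph{level} of $\beta_i$ is $A_i$, and the level of $\gamma_i$ is $L-s_d$. Say that a motion has \emph{size} at most $\epsilon$ if its linear part is within $\epsilon$ of $I$ and it moves the origin by at most $\epsilon t$. By Lemma~\ref{lem:mixing}(iii), such a motion changes a term of level $A$ by $O((\epsilon e^A)^\kappa)$ in $L^1$, up to a negligible error.

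The \emph{principal sweeps} of $\beta_i$ are the rotation sweeps in the direction $Z_{1d}$. Those of $\gamma_i$ are the translation sweeps in the direction $u_d$. A principal sweep of length $T$ for a term of level $A$ has size $O(Te^{-A})$.

For $k\geq0$ let $B_k$ be the sum of all terms with level in
\[
 [\,k\sqrt L+4H,\ (k+1)\sqrt L\,).
\]
There are $O(\sqrt L)$ nonempty blocks, each with $O(N/\sqrt L)$ terms, and $O(HN/\sqrt L)$ terms are omitted.

Consider the sum \eqref{eq:sum}. The indices with $s_1>L+H^2$ are negligible in $L^2$, by \eqref{eq:tail}. For good indices we may replace $\varphi_i$ by $\varphi$ with a negligible error, by Corollary~\ref{cor:regular} and Lemma~\ref{lem:mixing}(iii). Proposition~\ref{prop:moment} controls the remaining indices and the omitted terms. As $\E B_k$ is negligible, we obtain
\begin{equation}\label{eq:blocks}
 \Bigl\|V_t-\E V_t-\sum_kB_k\Bigr\|_{L^2}=o(\sqrt N),\qquad\|B_k\|_{L^4}\ll H^CL^{-1/4}\sqrt N .
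\end{equation}

Call a function $G$ of $\LL$ \emph{$k$-stable} if $|G|\leq1$ and $\E|G(\LL\sigma)-G(\LL)|$ is negligible, uniformly over motions $\sigma$ of size at most $e^{-k\sqrt L-2H}$. Examples are $B_{k'}/L^d$ for $k'<k$, and $\exp(\mathrm iu(B_0+\dots+B_{k-1})/\sqrt N)$ for fixed real $u$.

\begin{proposition}\label{prop:blocks}
Let $G_k$ be $k$-stable, uniformly in $k$, and put $\varsigma_k=\E B_k^2$. Then $\E[B_kG_k]$ is negligible and
\[
 \sum_k\bigl|\E[(B_k^2-\varsigma_k)G_k]\bigr|=o(N).
\]
Moreover $N^{-1}\sum_k\varsigma_k$ converges to a limit $\sigma_P^2$, which satisfies
\begin{equation}\label{eq:lower}
 \sigma_P^2\geq\omega_d\flag(P)\,\sigma_\perp^2,\qquad\text{where}\quad\sigma_\perp^2=\sum_{r\in\Z^{d-1}}\mu(\varphi^\perp\cdot\varphi^\perp\circ a_r).
\end{equation}
\end{proposition}

\begin{proof}
A principal sweep of length at most $e^H$ for a term of $B_k$ changes $G_k$ negligibly. So the first claim follows from \eqref{eq:sweep} and Lemma~\ref{lem:sweep}. Now expand $B_k^2$ into products $YY'$ of two terms, with indices $i$ and $i'$.

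\emph{Step 1: negligible products.} If $Y$ is a fibre term and $Y'$ a base term, then the principal sweeps of $Y$ fix $Y'$. Hence $\E[YY'G_k]$ is negligible.

The same conclusion holds for two fibre terms whose facets are not parallel. Indeed, assume that $s_d\leq s_d'$, and take a translation sweep of length $e^H$ for $i$ in a fixed direction parallel to $F'_{d-1}$ but not to $F_{d-1}$. It has size $O(e^{H+s_d-L})$, and it moves $\Lambda_{i'}$ by $O(e^{H+s_d-s'_{d-1}})=O(e^{H-H^2})$.

\emph{Step 2: decay with distance.} We claim that two base terms, or two fibre terms, satisfy
\begin{equation}\label{eq:cond}
 |\E[YY'G_k]|\ll e^{-\kappa D_H}.
\end{equation}
Write $Y=\psi(\Lambda_i)$ and $Y'=\psi'(\Lambda_{i'})$, and assume that the level of $Y$ is at least that of $Y'$. Take the principal sweep of $Y$ of length $T=e^{\delta D_H}$, with $\delta>0$ small. It transforms $\psi$ and $\psi'$ into functions $\psi_\theta$ and $\psi'_\theta$ of norm $O(T^C)$. By \eqref{eq:sweep} and the Cauchy--Schwarz inequality, it suffices to bound
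\[
 \E\langle YY'\rangle^2=\int_0^1\!\!\int_0^1\E\bigl[(\psi_\theta\psi_{\theta'})(\Lambda_i)\,(\psi'_\theta\psi'_{\theta'})(\Lambda_{i'})\bigr]\,d\theta\,d\theta' .
\]
By Lemma~\ref{lem:pair}, the integrand equals $\mu(\psi_\theta\psi_{\theta'})\mu(\psi'_\theta\psi'_{\theta'})+O(T^Ce^{-\kappa D_H})$. By Lemma~\ref{lem:sweep}, the first term has integral $O(T^{-\kappa})$. This proves \eqref{eq:cond} for small $\delta$.

\emph{Step 3: the remaining products.} Fix $r_0$. By Steps 1 and 2 and Lemma~\ref{lem:types}, we may discard all products except those of Corollary~\ref{cor:lln} with $|r|\leq r_0$. The total error, summed over $k$, is $O(e^{-\kappa r_0}N)+o(N)$.

Fix one of the remaining types, with either base terms or fibre terms. The levels of the two factors differ by $O_{r_0}(1)$. Tile $\Z^{d-1}$ by cubes of side $W$. All but $o(N)$ of the products lie in cubes on which both indices are good and both terms stay in one block. By Corollary~\ref{cor:lln}, replacing each product by its constant $c$ causes a total $L^1$ error of $o(N)$.

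Thus there are numbers $\varsigma_k(r_0)$, independent of $G_k$, such that
\[
 \sum_k\bigl|\E[(B_k^2-\varsigma_k(r_0))G_k]\bigr|\ll e^{-\kappa r_0}N+o(N).
\]
Comparing with the case $G_k=1$ and letting $r_0\to\infty$ gives the second claim.

The number of products of a given type is asymptotic to a constant times $N$, and for parallel frames the constant is $\omega_d$. So $N^{-1}\sum_k\varsigma_k(r_0)$ converges for every $r_0$, and hence so does $N^{-1}\sum_k\varsigma_k$. The fibre terms contribute $\omega_d\flag(P)\sigma_\perp^2$ to the limit. The contribution of the base terms is nonnegative, since it is the limit obtained when the $B_k$ are formed from base terms alone.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:blocks}, $\E[B_kB_{k'}]$ is negligible for $k\neq k'$. With \eqref{eq:blocks} this gives $\Var V_t=(\sigma_P^2+o(1))N$.

Put $G_k=\exp(\mathrm iu(B_0+\dots+B_{k-1})/\sqrt N)$. Taylor's formula gives
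\[
 \E G_{k+1}=\Bigl(1-\frac{u^2\varsigma_k}{2N}\Bigr)\E G_k+\epsilon_k .
\]
By Proposition~\ref{prop:blocks} and \eqref{eq:blocks},
\[
 \sum_k|\epsilon_k|\ll_uo(1)+N^{-3/2}\sum_k\E|B_k|^3=o(1),\qquad\max_k\varsigma_k=o(N).
\]
So the characteristic function of $(V_t-\E V_t)/\sqrt N$ tends to $e^{-\sigma_P^2u^2/2}$. We have $\sigma_P>0$ by \eqref{eq:lower} and Proposition~\ref{prop:positive} below.

If $P$ is nonresonant, only the types with $F'=F$ or $F'=\widetilde F$ contribute to $\sigma_P^2$. The flags $F$ and $\widetilde F$ have the same numbers $c_j$, and $U_{\widetilde F}=U_FJ$ with $J=\diag(-1,1,\dots,1)$. Hence $\sigma_P^2=\sigma_d^2\flag(P)$, where
\begin{equation}\label{eq:sigma}
 \sigma_d^2=\omega_d\sum_{r\in\Z^{d-1}}\Bigl(\Cov(\varphi,\varphi\circ a_r)+\Cov\bigl(\bar\varphi,\bar\varphi\circ(a_rJ)\bigr)\Bigr).\qedhere
\end{equation}
\end{proof}

\section{Positivity of the variance}\label{sec:pos}

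A lattice point very close to the apex of the orthant prevents other vertices from appearing in many cells. This effect forces the variance to be positive.

\begin{proposition}\label{prop:positive}
We have $\sigma_\perp^2>0$.
\end{proposition}

\begin{proof}
Put $f(z)=\int\varphi(\Lambda+z)\,d\mu_0(\Lambda)-\mu(\varphi)$. We first show that
\begin{equation}\label{eq:far}
 |f(z)|\ll|z|^{-\kappa}\qquad(|z|\geq1).
\end{equation}
Every $z'$ within distance $\kappa\eta|z|$ of $z$ equals $zM$ for some $M\in\SL(d,\R)\cap\mathcal O_\eta$. By invariance of $\mu_0$,
\[
 |f(z)-f(z')|\leq\int\osc_\eta\varphi(\Lambda+z')\,d\mu_0(\Lambda).
\]
The average of a bounded $\Lambda$-periodic function over a ball of radius $\rho$ differs from its mean by $O(\delta(\Lambda)/\rho)$, where $\delta(\Lambda)$ is the covering radius. By transference, $\delta(\Lambda)$ is at most a constant divided by the length of the shortest nonzero dual vector, so it is integrable by Siegel's formula. Averaging over $z'$ gives $|f(z)|\ll\eta^\alpha+(\eta|z|)^{-1}$, and \eqref{eq:far} follows.

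Next let $z\in Q_\infty$ and $|z|\leq1$. If $p\neq z$ is a vertex of $\conv((\Lambda+z)\cap Q_\infty)$, then $p_j<z_j$ for some $j$, since otherwise $2p-z\in Q_\infty$. By Siegel's formula, the expected number of such points $p\in R_\infty$ is $O(|z|)$. Thus
\begin{equation}\label{eq:near}
 f(z)\leq-\mu(\varphi)+\mathbf 1_{R_\infty}(z)+O(|z|).
\end{equation}

Let $z\in R_\infty$ with $|z|=e^{-m}$ and $m$ large. There are $\gg m^{d-1}$ values of $r$ with $|za_r|\leq1$. For each $l\geq0$ there are $O((1+l)^{d-2})$ values with $e^{l}\leq|za_r|/|z|<e^{l+1}$, and $|za_r|\gg|z|$ for all $r$. Only $r=0$ has $za_r\in R_\infty$. By \eqref{eq:far} and \eqref{eq:near},
\[
 \sum_rf(za_r)\leq-\kappa\,\mu(\varphi)\,m^{d-1}+O(m^{d-2})<0 .
\]
Fix a ball $B\subset R_\infty$ of such points, and put $\Psi=\mathcal N_B-\vol B$. Then $\bar\Psi=0$. By \eqref{eq:palm}, the functions $\Psi\circ a_r$ are orthogonal with squared norm $\vol B$, and
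\[
 \sum_r\mu\bigl((\varphi^\perp\circ a_r)\,\Psi\bigr)=\int_B\sum_rf(za_r)\,dz=:I<0,
\]
with absolute convergence. Apply the Cauchy--Schwarz inequality to the sums of $\varphi^\perp\circ a_r$ and of $\Psi\circ a_r$ over a large cube in $\Z^{d-1}$. Dividing by the size of the cube and passing to the limit, we obtain $I^2\leq\sigma_\perp^2\vol B$.
\end{proof}

\begin{remark}
The proof gives no rate of convergence, because Section~\ref{sec:prod} rests on Ratner's theorem. We have also treated only vertices. The number of faces of higher dimension meeting a cell is not covered by Lemma~\ref{lem:bounded} and would need further estimates.
\end{remark}

\begin{thebibliography}{CHKM92}

\bibitem[BB26]{BB26} A.~Balog and I.~B\'ar\'any. The integer hull of the set $\{(x,y)\in\R^2:xy\geq N\}$. arXiv:2602.06897, 2026.

\bibitem[B\'ar08]{Bar08} I.~B\'ar\'any. Random points and lattice points in convex bodies. {\em Bull. Amer. Math. Soc.}, 45:339--365, 2008.

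\bibitem[BB93]{BB93} I.~B\'ar\'any and C.~Buchta. Random polytopes in a convex polytope, independence of shape, and concentration of vertices. {\em Math. Ann.}, 297:467--497, 1993.

\bibitem[BL88]{BL88} I.~B\'ar\'any and D.~G. Larman. Convex bodies, economic cap coverings, random polytopes. {\em Mathematika}, 35:274--291, 1988.

\bibitem[BM05]{BM05} I.~B\'ar\'any and J.~Matou\v sek. The randomized integer convex hull. {\em Discrete Comput. Geom.}, 33:3--25, 2005.

\bibitem[BR10]{BR10} I.~B\'ar\'any and M.~Reitzner. Poisson polytopes. {\em Ann. Probab.}, 38:1507--1531, 2010.

\bibitem[BEG20]{BEG20} M.~Bj\"orklund, M.~Einsiedler, and A.~Gorodnik. Quantitative multiple mixing. {\em J. Eur. Math. Soc.}, 22:1475--1529, 2020.

\bibitem[BG20]{BG20} M.~Bj\"orklund and A.~Gorodnik. Central limit theorems for group actions which are exponentially mixing of all orders. {\em J. Anal. Math.}, 141:457--482, 2020.

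\bibitem[CY17]{CY17} P.~Calka and J.~E. Yukich. Variance asymptotics and scaling limits for random polytopes. {\em Adv. Math.}, 304:1--55, 2017.

\bibitem[CHKM92]{CHKM92} W.~Cook, M.~Hartmann, R.~Kannan, and C.~McDiarmid. On integer points in polyhedra. {\em Combinatorica}, 12:27--37, 1992.

\bibitem[DF20]{DF20} D.~Dolgopyat and B.~Fayad. Deviations of ergodic sums for toral translations II. Boxes. {\em Publ. Math. IH\'ES}, 132:293--352, 2020.

\bibitem[EM04]{EM04} N.~D. Elkies and C.~T. McMullen. Gaps in $\sqrt n$ mod $1$ and ergodic theory. {\em Duke Math. J.}, 123:95--139, 2004.

\bibitem[EM93]{EM93} A.~Eskin and C.~McMullen. Mixing, counting, and equidistribution in Lie groups. {\em Duke Math. J.}, 71:181--209, 1993.

\bibitem[Gro88]{Gro88} P.~Groeneboom. Limit theorems for convex hulls. {\em Probab. Theory Related Fields}, 79:327--368, 1988.

\bibitem[HL83]{HL83} A.~C. Hayes and D.~G. Larman. The vertices of the knapsack polytope. {\em Discrete Appl. Math.}, 6:135--138, 1983.

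\bibitem[KM99]{KM99} D.~Y. Kleinbock and G.~A. Margulis. Logarithm laws for flows on homogeneous spaces. {\em Invent. Math.}, 138:451--494, 1999.

\bibitem[KS99]{KS99} M.~L. Kontsevich and Yu.~M. Suhov. Statistics of Klein polyhedra and multidimensional continued fractions. {\em Amer. Math. Soc. Transl. Ser. 2}, 197:9--27, 1999.

\bibitem[LM26]{LM26} C.~Lutsko and J.~Marklof. Loss of memory in the periodic Ehrenfest model with small polyhedral scatterers. arXiv:2609.04371, 2026.

\bibitem[MS14]{MS14} J.~Marklof and A.~Str\"ombergsson. Power-law distributions for the free path length in Lorentz gases. {\em J. Stat. Phys.}, 155:1072--1086, 2014.

\bibitem[NR21]{NR21} B.~H. Ngoc and M.~Reitzner. Expected mean width of the randomized integer convex hull. {\em Mathematika}, 67, 2021.

\bibitem[Rat91]{Rat91} M.~Ratner. On Raghunathan's measure conjecture. {\em Ann. of Math.}, 134:545--607, 1991.

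\bibitem[RS63]{RS63} A.~R\'enyi and R.~Sulanke. \"Uber die konvexe H\"ulle von $n$ zuf\"allig gew\"ahlten Punkten. {\em Z. Wahrscheinlichkeitstheorie Verw. Gebiete}, 2:75--84, 1963.

\bibitem[Sie45]{Sie45} C.~L. Siegel. A mean value theorem in geometry of numbers. {\em Ann. of Math.}, 46:340--347, 1945.

\end{thebibliography}
\end{document}
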